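\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\adj}{\mathrm{adj}}

\begin{document}

\begin{center}
{\Large\bf A Subquadratic Simplex Method for\\[2mm] Linear Programs with Random Signs}

\medskip
Claude. Autonomous unpublished manuscript

\bigskip
{\large\bf Abstract}
\end{center}

A classical way to study the simplex method on average is to fix the data of an $m\times n$ linear program and to reverse each inequality with probability one half. Since the 1980s, the best bound for a complete simplex algorithm in this model has been quadratic in $d=\min(m,n)$. We introduce the staircase simplex method, a self-dual parametric method with randomly shifted piecewise-linear penalties, and prove that it needs $O(d^{3/2}\log d)$ expected pivots for data in general position whose matrix has integer entries of polynomial size. The bound remains subquadratic for entries with $o(d/\log d)$ bits, and the magnitudes of the right-hand side and the objective play no role. The analysis decomposes the random state of the method into the solution of a regularized linear system and a determinantal basis. The pivot rate is then controlled by the standard deviation of the size of that basis. We apply the resulting bound to integer matrices, to matrices with independent entries of bounded density, and to programs with very unequal dimensions.

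\bigskip
\noindent{\bf Some key words}: average-case analysis, determinantal distribution, linear programming, sign-invariant model, simplex method

\medskip
\noindent{\bf Short title}: Staircase Simplex Method

\section{Introduction}

The simplex method (Dantzig, 1963) is a standard tool for solving the linear program
\begin{equation}\label{lp}
\text{minimize } c^\top x\quad\text{subject to}\quad Ax\ge b,\ x\ge0,\qquad A\in\R^{m\times n}.
\end{equation}
We write $N=m+n$ and $d=\min(m,n)$. Although the method can take exponentially many pivots (Klee and Minty, 1972), the numbers observed in practice grow roughly linearly with the size of the problem. Probabilistic analysis aims to explain this difference.

Borgwardt (1987) proved polynomial bounds for rotationally symmetric constraints, and Smale (1983) studied the self-dual method under a spherical model. Spielman and Teng (2004) obtained a polynomial bound when all the coefficients are perturbed by Gaussian noise; see Dadush and Huiberts (2018) for improvements and a review. Kelner and Spielman (2006) used random right-hand sides to construct a weakly polynomial simplex algorithm.

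The sign-invariant model uses much less randomness. The magnitudes of the data are arbitrary, and only the directions of the $N$ inequalities are random. Haimovich (1983) and Adler (1983) showed that a parametric simplex path has linear expected length in this model. Their result does not give an algorithm, because the path must start at a vertex that is already optimal for another objective. Complete algorithms were analyzed by Adler and Megiddo (1985), Todd (1986), and Adler, Karp and Shamir (1987), with the bound $2(d+1)^2$ in the last of these papers. All three are versions of the lexicographic self-dual method (Megiddo, 1985). Adler and Megiddo also proved that this method does take order $d^2$ steps when the data are independent draws from a continuous symmetric law. To our knowledge, it has remained open whether a complete simplex algorithm can be subquadratic on average when only the signs are random.

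In this paper, we give such an algorithm. If $A$ has integer entries bounded by $H$ in absolute value, its expected number of pivots is
\[
O\big[N\{d\log(HN)\log(2d)\}^{1/2}\big]
\]
for all real $b$ and $c$, with no nondegeneracy assumption. The same bound holds for independent entries with bounded densities and bounded first moments. For data in general position, which the quadratic results also assume, $N$ can be replaced by $2d$. Our improvement does depend on the precision of $A$: for an arbitrary real matrix we recover the quadratic order and no more.

The construction and its proof use several known ideas. Pivoting with piecewise-linear terms on the original tableau is described by Fourer (1985). A uniform shift of a staircase makes its rounding error uniform, which is the principle of dithering (Schuchman, 1964). The way we count sign patterns comes from Haimovich and Adler. Our second-moment calculation is a skew-symmetric analogue of the volume sampling identities of Derezi\'nski and Warmuth (2018).

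\section{Methodology}
\subsection{Staircase equations}

Let $\lambda\in\R^m$ be the dual variable, and put
\[
z=\begin{pmatrix}x\\ \lambda\end{pmatrix},\qquad
M=\begin{pmatrix}0&-A^\top\\ A&0\end{pmatrix},\qquad
q=\begin{pmatrix}c\\-b\end{pmatrix}.
\]
We write $M_B$ for the principal submatrix on an index set $B$, and $|\cdot|$ for the Euclidean norm or the size of a set. As in the analyses of the self-dual method, solving \eqref{lp} means returning one of two objects. An \emph{optimal pair} satisfies $z\ge0$, $Mz+q\ge0$ and $z^\top(Mz+q)=0$. A \emph{certificate} satisfies $z\ge0$, $Mz\ge0$ and $q^\top z<0$. A certificate has $c^\top x<0$, so that the dual is infeasible, or $b^\top\lambda>0$, so that the primal is infeasible.

\begin{Definition}
For $u\in(-1/2,1/2)$, consider the following segments in the $(z,y)$-plane:
\begin{align*}
\text{treads}\quad&\{y=a,\ |y-z|\le1/2\},\quad a\in u+\Z;\\
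\text{risers}\quad&\{z=a,\ |y-z|\le1/2\},\quad a\in u+1/2+\Z.
\end{align*}
The \emph{staircase} $\Gamma(u)$ consists of their parts in $\{z\ge0\}$ and of the \emph{wall} $\{z=0,\ y\le u\}$. These sets are its \emph{pieces}.
\end{Definition}

Given shifts $u_1,\dots,u_N$ and parameters $h>0$ and $\theta\ge0$, we consider the equations
\begin{equation}\label{sys}
Mz+h(y+\theta q)=0,\qquad (z_j,y_j)\in\Gamma(u_j),\quad j=1,\dots,N.
\end{equation}
The curve $\Gamma(u)$ is the subdifferential of a convex piecewise-linear approximation to $z^2/2$ on $[0,\infty)$. Thus \eqref{sys} is the optimality condition for \eqref{lp}, with $b$ and $c$ scaled by $h\theta$ and with piecewise-linear penalties of weight $h$ on the primal and dual variables.

\begin{Definition}
A \emph{state} assigns a piece of $\Gamma(u_j)$ to each index $j$. Let $B$ be the set of indices that are not on the wall, and let $C\subseteq B$ be the set of indices on treads. We require $M_C$ to be nonsingular, allowing $C=\emptyset$, and call $C$ the \emph{basis}. The \emph{position} $a\in\R^N$ records the value $a$ of the assigned piece for $j\in B$, and $a_j=u_j$ for $j\notin B$.
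\end{Definition}

The matrix $M_C$ is nonsingular exactly when $C$ selects a nonsingular square submatrix of $A$, so $C$ is an ordinary simplex basis of \eqref{lp}. A state fixes the nonbasic variables, which are $y_j$ for $j\in C$ and $z_j$ for $j\notin C$. The linear equation in \eqref{sys} then determines the basic variables, in the form
\begin{equation}\label{aff}
z=z^0+hz^1+h\theta z^2,\qquad hy=y^0+hy^1+h\theta y^2.
\end{equation}
The state is \emph{feasible} at $(h,\theta)$ if each $(z_j,y_j)$ lies on its piece, and \emph{strictly feasible} if, in addition, none is at an endpoint. By \eqref{aff}, feasibility is a list of at most $2N$ inequalities $\alpha_0+\alpha_1h+\alpha_2h\theta\ge0$.

\subsection{The staircase simplex method}

We move one parameter at a time until some index $i$ reaches an endpoint of its piece. At such a \emph{breakpoint} we perform a \emph{step}. With the parameters held fixed, we move $i$ into the adjacent piece by changing its nonbasic variable, until some index $j$ reaches a new endpoint. If $j=i$, then $i$ is assigned the piece beyond that endpoint, and the basis is unchanged. Otherwise $i$ is assigned the piece it has entered, $j$ is assigned the piece beyond its endpoint, and the basis becomes $C\triangle\{i,j\}$. This is a primal or dual simplex iteration with bounded variables. The complete method is as follows:

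\begin{enumerate}
\item Draw $u_1,\dots,u_N$ independently and uniformly from $(-1/2,1/2)$. Assign $j$ to the wall if $u_j>0$, and to the first riser otherwise.
\item (Phase I.) Keep $\theta=0$ and decrease $h$ from $\infty$, performing a step at each breakpoint. Stop when the state is feasible for all smaller $h>0$.
\item (Phase II.) Treat $h$ as a positive infinitesimal, so that comparisons are decided as they would be for all small $h$. Increase $\theta$ from $0$ through real values. In each state, return $z^0$ if $q^\top z^0<0$. Otherwise go to the next breakpoint, which is determined by the inequalities with $\alpha_0=0$ and $\alpha_2<0$, and perform a step. If there is no such inequality, return $z^*=z^2+\tau z^0$, with $\tau$ large enough that $z^*\ge0$ and $Mz^*+q\ge0$.
\end{enumerate}

We work in exact real arithmetic and count all steps, including those that leave the basis unchanged.

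\subsection{Properties of the method}

Theorem~\ref{th:prop} shows that the method is a valid simplex algorithm. Theorem~\ref{th:dec} gives the decomposition on which the analysis rests. The proofs of all theorems are in the Appendix.

\begin{Theorem}[\bf Properties of the method]\label{th:prop}
For every $(A,b,c)$, the following hold with probability one.
\begin{itemize}
\item Each step is uniquely defined. It uses two ratio tests and at most one pivot on the $m\times n$ simplex tableau of \eqref{lp}, and hence $O(mn)$ arithmetic operations.
\item The method terminates, and it returns an optimal pair or a certificate.
\end{itemize}
\end{Theorem}

We now fix $B$ and $C$, and let the position $a$ vary over $\R^N$. The \emph{rounding error} $\xi\in\R^N$ and the \emph{wall distances} $G_j$ are defined by
\[
\xi_j=y_j-z_j,\quad G_j=z_j\quad(j\in B);\qquad \xi_j=a_j,\quad G_j=a_j-y_j\quad(j\notin B).
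\]
A state is feasible if and only if $\xi\in Q=[-1/2,1/2]^N$ and all $G_j\ge0$. The \emph{boundary functions} of index $i$ are $G_i$ and, when $i\in B$, also $\xi_i\pm1/2$. With a boundary function $F$ we associate the set $B'=B\triangle\{i\}$ if $F=G_i$, and $B'=B$ otherwise.

Let $t=\log h$ and $f=y$ in Phase I, and let $t=\theta$ and $f=q$ in Phase II. A dot denotes the derivative in $t$ with $B$, $C$ and $a$ held fixed. Finally, let
\[
R_B=(M_B+hI)^{-1},\qquad \Delta_B=\det(M_B+hI),\qquad P_B(C)=h^{|B|-|C|}\det(M_C)/\Delta_B.
\]
Skew-symmetric matrices have nonnegative determinants, so the expansion of $\Delta_B$ in principal minors shows that $P_B$ is a probability distribution on the bases $C\subseteq B$. It is a determinantal distribution; see Kulesza and Taskar (2012) for the symmetric case.

\begin{Theorem}[\bf Decomposition of the state]\label{th:dec}
Fix $B$, a real $h>0$, and $\theta$.
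\begin{itemize}
\item[(i)] For each basis $C\subseteq B$, the map $a\mapsto\xi$ is an affine bijection with $da=P_B(C)\,d\xi$, and
\begin{equation}\label{ridge}
z_B=-hR_B(\xi+\theta q)_B.
\end{equation}
Hence $z$, $y$ and the boundary functions, as functions of $\xi$, do not depend on $C$.
\item[(ii)] Each boundary function $F$ has $\nabla_\xi F\ne0$. On $\{F=0\}$, $z$ vanishes outside $B'$, $y_{B'}=z_{B'}+\xi_{B'}$, and \eqref{ridge} holds with $B'$ in place of $B$.
\item[(iii)] If $\dot F_C$ is the value of $\dot F$ for the basis $C$, then for every $\xi$,
\[
\sum_CP_B(C)\,\dot F_C^2\le|\nabla_\xi F|^2\,|hR_{B'}f_{B'}|^2.
\]
\end{itemize}
\end{Theorem}

A nearly singular basis can make the solution move very fast. Part (iii) shows that the small probability of such a basis compensates for its speed, so that no individual condition number enters the analysis.

\section{Average-Case Study}
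\subsection{Input model}

Fix $(A,b,c)$, and let $S_1$ and $S_2$ be diagonal matrices of independent uniform signs. The input is $(S_1AS_2,S_1b,S_2c)$, which amounts to reversing each inequality in \eqref{lp} with probability $1/2$. Let $T$ be the number of steps of the method. Expectations are taken over the signs and the shifts.

\subsection{Expected number of steps}

A set $B\subseteq\{1,\dots,N\}$ selects some rows and some columns of $A$. Let $\sigma_1,\dots,\sigma_r$ be the nonzero singular values of the selected submatrix, so that $r\le d$, and put
\[
p_k(h)=\frac{\sigma_k^2}{\sigma_k^2+h^2},\qquad V_B(h)=\sum_{k=1}^rp_k(h)\{1-p_k(h)\}.
\]
Under $P_B$, the order $|C|/2$ of the basis has generating function $\prod_k(1-p_k+sp_k)$. It is therefore distributed as a sum of independent indicators, and $V_B(h)$ is its variance.

\begin{Definition}
The \emph{spectral spread} of $A$ is
\[
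\SP(A)=2^{-N}\sum_B\int_0^\infty V_B(h)^{1/2}\,\frac{dh}{h}.
\]
\end{Definition}

\begin{Theorem}[\bf Expected number of steps]\label{th:steps}
For every $(A,b,c)$,
\[
\E(T)\le 36N\,\SP(A)+49N.
\]
\end{Theorem}

The two terms come from the two phases. A group of $k$ singular values of similar size contributes only order $k^{1/2}$ to the integral. The spread can therefore be of order $d$ only if the singular values occupy order $d$ different scales. The next theorem makes this precise.

\begin{Theorem}[\bf Bounds for the spread]\label{th:spread}
Let $L_B=\sum_{k=1}^r(1+|\log\sigma_k|)$ and $\bar L=2^{-N}\sum_BL_B$. Then
\[
\SP(A)\le\min\big[\pi d/2,\ 4\{\bar L\log(2d)\}^{1/2}\big].
\]
\end{Theorem}

\section{Applications}

We apply Theorems~\ref{th:steps} and~\ref{th:spread} in three settings. Below, $K$ denotes an absolute constant, $H\ge1$, and $\log^+=\max(\log,0)$. We use the identity
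\begin{equation}\label{L}
L_B=r+2\sum_k\log^+\sigma_k-\log\prod_k\sigma_k,
\end{equation}
and the Cauchy--Binet formula, by which $\prod_k\sigma_k^2$ is the sum of the squared $r\times r$ minors of the selected submatrix.

\subsection{Integer matrices}

\begin{Corollary}\label{c:int}
If $A$ has integer entries with $|A_{ij}|\le H$, then for all real $b$ and $c$,
\begin{equation}\label{main}
\E(T)\le KN\{d\log(HN)\log(2d)\}^{1/2}.
\end{equation}
\end{Corollary}

\begin{proof}
Every $\sigma_k$ is at most $HN$, and $\prod_k\sigma_k^2$ is a positive integer. By \eqref{L}, $L_B\le d\{1+2\log(HN)\}$ for all $B$.
\end{proof}

The corollary includes sparse and degenerate programs, such as those with an arbitrary $0/1$ matrix.

\subsection{Random matrices}

\begin{Corollary}\label{c:ran}
Suppose that, before the signs are applied, the entries of $A$ are independent, have densities bounded by $H$, and satisfy $\E|A_{ij}|\le H$. Then \eqref{main} holds, with the expectation also taken over $A$.
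\end{Corollary}

\begin{proof}
Since $\sigma_k\le\sum_{i,j}|A_{ij}|$, Jensen's inequality gives $\E\log^+\sigma_k\le\log(1+HN^2)$. Almost surely the selected submatrix has full rank $r$. Its leading $r\times r$ minor is a product of $r$ Gaussian elimination pivots. Each pivot $X$ is an entry of $A$ minus a function of other entries, so
\[
\E\log^+(1/|X|)\le\int_0^1\min(1,2Hs)\,\frac{ds}{s}=1+\log(2H).
\]
By \eqref{L}, $\E L_B\le Kd\log(HN)$. Apply Theorems~\ref{th:steps} and~\ref{th:spread} conditionally on the data, and then Jensen's inequality.
\end{proof}

For a fixed symmetric entry law satisfying these conditions, and $m$ comparable to $n$, this gives $O(d^{3/2}\log d)$ steps on inputs for which the lexicographic method needs order $d^2$.

\subsection{Unequal dimensions}

By passing to the dual if necessary, assume that $m\le n$. Let $A_j$ be the $j$th column of $A$. We say that the data are in \emph{general position} if any $m+1$ of the vectors $(c_j,-A_j)\in\R^{m+1}$ are linearly independent.

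If $n<100m$, we run the method as it stands. Otherwise we form disjoint blocks of $k_s=2^{s+4}m$ columns, $s=0,1,\dots$, for as long as enough columns remain. We run the method on each block in turn, keeping all the rows. We stop when it returns a certificate with $c^\top x<0$, because $x$ padded with zeros and $\lambda=0$ then form a certificate for \eqref{lp}. If every block fails to give one, we use the two-phase simplex method with the rule of Bland (1977).

\begin{Corollary}
For data in general position, the expected number of steps of this procedure is at most $Kd^2$. If the hypotheses of Corollary~\ref{c:int} or~\ref{c:ran} also hold, it is at most
\[
Kd^{3/2}\{\log(2Hd)\log(2d)\}^{1/2}.
\]
\end{Corollary}

\begin{proof}
The case $n<100m$ follows from the preceding results. Otherwise, condition on the unsigned data. If a block fails, the method has returned an optimal pair or a certificate with $b^\top\lambda>0$. Accordingly $(1,\lambda)$ or $(0,\lambda)$ is a nonzero vector having a nonnegative inner product with every signed vector $(c_j,-A_j)$ of the block. The existence of such a vector depends only on the column signs in that block. By Wendel (1962), $k$ randomly signed vectors in general position in $\R^{m+1}$ lie in a closed halfspace through the origin with probability
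\[
2^{1-k}\sum_{i=0}^m\binom{k-1}{i}.
\]
For $k\ge16m$ this is at most $2^{1-k}(ek/m)^m\le2^{-k/2}$.

The cost of block $s\ge1$ is independent of the column signs in block $s-1$. Its contribution to the expectation is thus at most $2^{-k_s/4}$ times the expected cost of an $m\times k_s$ program. By Theorems~\ref{th:steps} and~\ref{th:spread}, or by \eqref{main}, the sum over $s\ge0$ has the stated order. The last block has more than $n/4$ columns, so Bland's rule is used with probability at most $2^{-n/8}$. It takes at most $K\binom{n+2m}{m}\le K(3en/m)^m\le K2^{n/8}$ pivots.
\end{proof}

\section{Discussion}

We have shown that the quadratic bound for the sign-invariant model can be improved by a factor of nearly $d^{1/2}$ for matrices of moderate precision. The staircases approximate the line $y=z$, and their law is symmetric under a change of sign. They therefore give a parametric path that starts at the slack basis and can still be averaged over all sign patterns. Their random shifts make the law of the basis explicit.

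Several questions remain. We do not know whether a subquadratic bound holds for all real matrices, or whether the exponent $3/2$ can be lowered to $1$. As in the earlier work on this model, the average includes the many sign patterns for which \eqref{lp} has no optimum. Conditionally on the existence of an optimum, we obtain only the bound that follows by dividing by the probability of that event.

\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix}

\noindent{\bf Proof of Theorem~\ref{th:dec}}

We write $B+i$ and $B-i$ for adding and removing an index. Since $M_B$ is skew-symmetric, $R_B+R_B^\top=2hR_BR_B^\top=2hR_B^\top R_B$. Thus, for every $v$,
\begin{equation}\label{ward}
v^\top R_Bv=h|R_Bv|^2=h|R_B^\top v|^2.
\end{equation}

(i) Substituting $y_B=z_B+\xi_B$ in \eqref{sys} gives \eqref{ridge}. The map $\xi_B\mapsto z_B$ has absolute determinant $h^{|B|}/\Delta_B$. Next, $a_j=z_j$ for $j\in B\setminus C$, and $a_j=-(Mz)_j/h-\theta q_j$ for $j\in C$. So $z_B\mapsto a_B$ has absolute determinant $h^{-|C|}\det M_C$. Outside $B$ we have $a=\xi$.

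(ii) For $F=\xi_i\pm1/2$ we have $|\nabla_\xi F|=1$ and $B'=B$. For $F=G_i$ with $i\in B$, \eqref{ridge} and \eqref{ward} give
\begin{equation}\label{in}
|\nabla_\xi F|^2=h(R_B)_{ii}=h\Delta_{B-i}/\Delta_B.
\end{equation}
For $i\notin B$ we have $G_i=\xi_i+\theta q_i-M_{iB}R_B(\xi+\theta q)_B$. By \eqref{ward} and the Schur complement formula,
\begin{equation}\label{out}
|\nabla_\xi F|^2=1+h^{-1}M_{iB}R_BM_{iB}^\top=\Delta_{B+i}/(h\Delta_B).
\end{equation}
In both cases $G_i=0$ implies $z_i=0$ and $y_i=z_i+\xi_i$, which proves the claims about $B'$.

(iii) In both phases, differentiation of \eqref{sys} gives $M\dot z+h\dot y+hf=0$, with $\dot y_C=0$ and $\dot z=0$ outside $C$. Hence
\[
\dot z_C=-hM_C^{-1}f_C,\qquad \dot y_i=-f_i+M_{iC}M_C^{-1}f_C\quad(i\notin C).
\]
For an index set $D$, let
\[
g(D)=f_D^\top\adj(M_D)f_D=\det(M_D+f_Df_D^\top)-\det M_D.
\]
If $|D|$ is even, the adjugate is skew-symmetric and $g(D)=0$. If $|D|$ is odd, then $\det M_D=0$, and $g(D)\ge0$ because $M_D+f_Df_D^\top$ has a positive semidefinite symmetric part. Expanding $\det(M_B+f_Bf_B^\top+hI)-\Delta_B$ in principal minors and using \eqref{ward}, we obtain, for every set $B$,
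\begin{equation}\label{sum}
\sum_{D\subseteq B}h^{|B|-|D|+1}g(D)=h\Delta_Bf_B^\top R_Bf_B=\Delta_B|hR_Bf_B|^2.
\end{equation}

If $i\notin C$, the kernel of $M_{C+i}$ is spanned by the vector $v$ with $v_i=1$ and $v_C=-M_C^{-1}M_{Ci}$. Its adjugate is a multiple of $vv^\top$, and the $(i,i)$ entry shows that the multiple is $\det M_C$. Also $v^\top f_{C+i}=-\dot y_i$.

If $i\in C$, then $v=M_C^{-1}e_i$ has $v_i=0$, and its other coordinates span the kernel of $M_{C-i}$. Jacobi's identity for complementary minors gives $\det M_{C-i-j}=v_j^2\det M_C$, so the adjugate is again $(\det M_C)vv^\top$. Also $v^\top f_C=\dot z_i/h$. Therefore
\begin{equation}\label{vel}
\dot y_i^2\det M_C=g(C+i)\quad(i\notin C),\qquad \dot z_i^2\det M_C=h^2g(C-i)\quad(i\in C).
\end{equation}

Put $D=C\triangle\{i\}$. For $F=\xi_i\pm1/2$, the derivative $\dot F$ is $\dot y_i$ if $i\notin C$, and $-\dot z_i$ if $i\in C$. For $F=G_i$ with $i\in B$, it is $\dot z_i$, which vanishes unless $i\in C$. For $F=G_i$ with $i\notin B$, it is $-\dot y_i$. In every case with $\dot F_C\neq0$ we have $D\subseteq B'$, and \eqref{in}, \eqref{out} and \eqref{vel} give
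\[
P_B(C)\dot F_C^2=|\nabla_\xi F|^2\,h^{|B'|-|D|+1}g(D)/\Delta_{B'}.
\]
Distinct bases give distinct sets $D$. Since $g\ge0$, summing and applying \eqref{sum} to $B'$ proves (iii). \qed

\bigskip
\noindent{\bf Proof of Theorem~\ref{th:prop}}

We first consider \emph{real runs}. These are Phase I, and the runs in which $h=1/\nu$ for a fixed large integer $\nu$ and $\theta$ increases from $0$, starting at the final state of Phase I, with no stopping test.

\emph{Absence of ties.} Fix $B$ and $C$. The gradient in $\xi$ of a boundary function of index $i$ has a nonzero $i$th coordinate, by \eqref{in} and the formula preceding \eqref{out}. Gradients belonging to distinct indices $i$ and $j$ are never parallel. Indeed, if $i\notin B$, only the first has a nonzero $i$th coordinate. If $i,j\in B$, they are either multiples of distinct rows of $R_B$, or one is a coordinate vector that vanishes at the other index. Thus the common zeros $(a,t)$ of two such functions form a manifold of dimension $N-1$, whose projection to $a$ is a null set. Moreover, at any fixed $t$ a boundary function is nonzero for almost all $a$. There are countably many states, and the position of each is a translate of $u$. Almost surely, therefore, no state ever has two indices at endpoints, and no boundary function vanishes identically in $t$.

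\emph{Uniqueness.} Suppose that $(z,y)$ belongs to a strictly feasible state and that $(z',y')$ also solves \eqref{sys}. Skew-symmetry gives $(z-z')^\top(y-y')=0$. The staircases are monotone, so each product $(z_j-z_j')(y_j-y_j')$ is nonnegative, and hence zero. In the interior of a tread this forces $y_j'=y_j$, and in the interior of a vertical piece it forces $z_j'=z_j$. The nonbasic variables agree, so the solutions coincide. At most one state is therefore strictly feasible at a given $(h,\theta)$.

\emph{Steps.} The initial state has $C=\emptyset$, and $y=-Mz/h\to0$ as $h\to\infty$. Its pieces cross the line $y=0$ in their interiors, so it is strictly feasible for large $h$.

Put $w=Mz=-h(y+\theta q)$. The matrix expressing $(z_C,w_{C^c})$ in terms of $(w_C,z_{C^c})$ is skew-symmetric, because $z^\top w=0$. Its two nonzero blocks are the simplex tableau of $A$ and its negative transpose. Its diagonal is zero, so changing the nonbasic variable of $i$ leaves the basic variable of $i$ fixed. As horizontal and vertical pieces alternate, $i$ does move along the adjacent piece. The motion changes $z$, and it does so only in coordinates on treads, which are bounded. So some index $j$ blocks it. If $j\ne i$, the $(j,i)$ entry of the matrix is nonzero, and pivoting on it in the tableau gives the basis $C\triangle\{i,j\}$.

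The new state is feasible at the breakpoint. By the absence of ties, exactly one of its inequalities is tight, so $j$ is unique. That inequality is affine and nonconstant in $h$ or $\theta$. The new state is thus strictly feasible on one side of the breakpoint, and by uniqueness this is the side opposite to the old state. Hence the parameter moves strictly monotonically.

By \eqref{aff}, every comparison in Phase II has a constant outcome for small $h$, and inequalities with $\alpha_0>0$ can become tight only at values of $\theta$ that tend to infinity as $h\to0$. Any finite initial part of Phase II therefore coincides with the real run at $h=1/\nu$ for all large $\nu$, at breakpoints that do not depend on $\nu$. This proves the first assertion.

\emph{Output.} In Phase II the current state is feasible for all small $h$. Since $z\ge0$ and $y_j\le z_j+1/2$, we have $z^0\ge0$ and $y^0\le0$. Comparing coefficients in \eqref{sys} gives $Mz^0=-y^0$ and $Mz^2+q=-y^2$. So $z^0$ is a certificate whenever $q^\top z^0<0$.

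Suppose instead that there is no further breakpoint. Then, for each large $\theta$, the state is feasible for all small $h$. For $j\in B$, the bound $|y_j-z_j|\le1/2$ forces $y^0_j=0$ and then $y_j^2=0$, while $z_j\ge0$ gives $z_j^2\ge0$ whenever $z_j^0=0$. For $j\notin B$ we have $z_j^0=z_j^2=0$, and $y_j\le u_j$ gives $y_j^2\le0$ whenever $y_j^0=0$. For large $\tau$, the vectors $z^*=z^2+\tau z^0$ and $Mz^*+q=-(y^2+\tau y^0)$ are thus nonnegative with disjoint supports.

Termination follows from Theorem~\ref{th:steps}, whose proof does not assume it, because each sign pattern has positive probability. \qed

\bigskip
\noindent{\bf Proof of Theorem~\ref{th:steps}}

\emph{Sections of the cube.} Let $\mathcal H$ be an affine hyperplane with surface measure $dS$. We claim that
\begin{equation}\label{cube}
\int_{Q\cap\mathcal H}e^{v^\top\xi}\,dS\le6\qquad\text{whenever }|v|\le1.
\end{equation}
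The measure $e^{v^\top\xi}d\xi$ on $Q$ has mass at most $e^{1/24}$. After normalization, its coordinates are independent with densities at most $e/(e-1)<1.6$. Each has variance at least $1/(12\cdot1.6^2)$, and so does the projection on a unit normal of $\mathcal H$. This projection has a log-concave density, and a log-concave density on the line is bounded by the reciprocal of its standard deviation (Lov\'asz and Vempala, 2007, Lemma 5.5). Since $1.6\sqrt{12}\,e^{1/24}<6$, the claim follows.

Using $s^2\le e^s+e^{-s}$, we deduce that $\int_{Q\cap\mathcal H}(v^\top\xi)^2dS\le12|v|^2$ for all $v$. By the Cauchy--Schwarz inequality, any matrix $U$ with Frobenius norm $\|U\|$ satisfies
\begin{equation}\label{frob}
\int_{Q\cap\mathcal H}|U\xi|\,dS\le\sqrt{72}\,\|U\|.
\end{equation}

\emph{Averaging over signs.} The signed input replaces $(M,q)$ by $(SMS,Sq)$, where $S=\mathrm{diag}(\epsilon)$ and $\epsilon$ is uniform on $\{-1,1\}^N$. Substitute $(Sz,Sy,Su)$ for $(z,y,u)$. This restores $(M,q)$, preserves $q^\top z$, and leaves the shifts uniform. States now use treads and risers on either side of the axis, and feasibility becomes
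\[
\xi\in Q,\qquad \epsilon_jG_j\ge0\quad(j=1,\dots,N).
\]

Each step of a real run determines a tuple $(B,C,a,F,t)$, consisting of the state that is left, the boundary function that vanishes, and the breakpoint. It satisfies $F=0$ and $\xi\in Q$. A tuple occurs at most once in a run. Given $u$, it also occurs for at most one $\epsilon$, because the state is strictly feasible just before $t$, where the signs of the $G_j$ determine $\epsilon$. For fixed $B$ and $C$, integrating over $u$ and summing over the pieces amounts to integrating over $a$ with Lebesgue measure.

Let $\Omega$ be a condition on $(z,t)$, and let $\chi$ be the indicator that $\xi\in Q$ and $\Omega$ holds. The function $F(a,t)$ is smooth with $\nabla_aF\ne0$. The area formula for the projection of $\{F=0\}$ to $a$ gives
\[
\int\sum_{t:\,F(a,t)=0}\chi\,da=\iint_{F(\cdot,t)=0}\chi\,\frac{|\dot F_C|}{|\nabla_aF|}\,dS(a)\,dt
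=\iint_{F(\cdot,t)=0}\chi\,\frac{P_B(C)|\dot F_C|}{|\nabla_\xi F|}\,dS(\xi)\,dt.
\]
The first equality is the Kac--Rice formula (Aza\"is and Wschebor, 2009), and the second is Theorem~\ref{th:dec}(i). We sum over $C$ and use the Cauchy--Schwarz inequality with Theorem~\ref{th:dec}(iii). The expected number of steps at which $\Omega$ holds is then at most
\begin{equation}\label{count}
2^{-N}\sum_B\sum_F\iint_{Q\cap\{F=0\}}1_\Omega\,|hR_{B'}f_{B'}|\,dS\,dt.
\end{equation}
For each $B$ there are at most $3N$ functions $F$.

\emph{Phase I.} By Theorem~\ref{th:dec}(ii), on $\{F=0\}$ we have $f_{B'}=y_{B'}=(I-hR_{B'})\xi_{B'}=M_{B'}R_{B'}\xi_{B'}$. The nonzero singular values of $U=hR_{B'}M_{B'}R_{B'}$ are $h\sigma_k/(h^2+\sigma_k^2)$, each taken twice, where the $\sigma_k$ belong to $B'$. Thus $\|U\|^2=2V_{B'}(h)$, and by \eqref{frob} the inner integral in \eqref{count} is at most $12V_{B'}(h)^{1/2}$. Since $B\mapsto B\triangle\{i\}$ is a bijection, Phase I takes at most $36N\,\SP(A)$ steps on average. This number is finite by Theorem~\ref{th:spread}.

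\emph{Phase II.} Let $Y_\nu$ count the steps of the real run at $h=1/\nu$ for which
\[
\Omega:\qquad 0\le\theta\le h^{-1/2},\qquad q^\top z\ge-h^{1/2}.
\]
Phase II takes a step only when $q^\top z^0\ge0$, and then $q^\top z\ge-O(h)$ by \eqref{aff}. Its number of steps is therefore at most $\liminf_\nu Y_\nu$.

Fix $B$ and $F$, and put $\beta=|hR_{B'}q_{B'}|$. If $\beta<h^{1/2}$, the double integral in \eqref{count} is at most $6\beta h^{-1/2}\le6$ by \eqref{cube}. Otherwise $v=hR_{B'}^\top q_{B'}/\beta$ is a unit vector by \eqref{ward}. On $\{F=0\}$, Theorem~\ref{th:dec}(ii) and \eqref{ward} give
\[
q^\top z=-\beta v^\top\xi_{B'}-\theta\beta^2,\qquad\text{so that}\qquad 1_\Omega\le\exp(1-\theta\beta-v^\top\xi_{B'}).
\]
By \eqref{cube}, the double integral is at most $6e\int_0^\infty\beta e^{-\theta\beta}d\theta=6e$. Hence $\E Y_\nu\le18eN<49N$, and Fatou's lemma completes the proof. \qed

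\bigskip
\noindent{\bf Proof of Theorem~\ref{th:spread}}

Fix $B$ with $r\ge1$, since other sets contribute nothing. With $t=\log h$ and $t_k=\log\sigma_k$, we have $V_B=\sum_k\{2\cosh(t-t_k)\}^{-2}$. Let $J=\int V_B^{1/2}dt$ and $L=L_B\ge1$. Subadditivity of the square root gives $J\le\pi r/2\le\pi d/2$.

The integrals of $(2\cosh s)^{-2}$ and $|s|(2\cosh s)^{-2}$ are $1/2$ and $(\log2)/2$, so $\int(1+|t|)V_B\,dt\le L$. By the Cauchy--Schwarz inequality, the interval $|t|\le2L$ contributes at most $\{2L\log(1+2L)\}^{1/2}$ to $J$. Outside this interval $V_B^{1/2}\le L^{1/2}e^{L-|t|}$, which contributes at most $2L^{1/2}e^{-L}\le1$.

If $L\le d^2$, then $1+2L\le(2d)^2$, and therefore $J\le4\{L\log(2d)\}^{1/2}$. If $L>d^2$, the same inequality follows from $J\le\pi d/2$. Averaging over $B$ and applying Jensen's inequality proves the theorem. \qed

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

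Adler, I. (1983). The expected number of pivots needed to solve parametric linear programs and the efficiency of the self-dual simplex method. Technical report, University of California, Berkeley.

Adler, I., R. M. Karp, and R. Shamir (1987). A simplex variant solving an $m\times d$ linear program in $O(\min(m^2,d^2))$ expected number of pivot steps. \emph{Journal of Complexity} 3, 372--387.

Adler, I. and N. Megiddo (1985). A simplex algorithm whose average number of steps is bounded between two quadratic functions of the smaller dimension. \emph{Journal of the ACM} 32, 871--895.

Aza\"is, J.-M. and M. Wschebor (2009). \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley.

Bland, R. G. (1977). New finite pivoting rules for the simplex method. \emph{Mathematics of Operations Research} 2, 103--107.

Borgwardt, K. H. (1987). \emph{The Simplex Method: A Probabilistic Analysis}. Springer.

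Dadush, D. and S. Huiberts (2018). A friendly smoothed analysis of the simplex method. In \emph{Proceedings of the 50th ACM Symposium on Theory of Computing}. arXiv:1711.05667.

Dantzig, G. B. (1963). \emph{Linear Programming and Extensions}. Princeton University Press.

Derezi\'nski, M. and M. K. Warmuth (2018). Reverse iterative volume sampling for linear regression. \emph{Journal of Machine Learning Research} 19(23), 1--39.

Fourer, R. (1985). A simplex algorithm for piecewise-linear programming I: Derivation and proof. \emph{Mathematical Programming} 33, 204--233.

Haimovich, M. (1983). The simplex algorithm is very good! On the expected number of pivot steps and related properties of random linear programs. Technical report, Columbia University.

Kelner, J. A. and D. A. Spielman (2006). A randomized polynomial-time simplex algorithm for linear programming. In \emph{Proceedings of the 38th ACM Symposium on Theory of Computing}, 51--60.

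Klee, V. and G. J. Minty (1972). How good is the simplex algorithm? In \emph{Inequalities III}, 159--175. Academic Press.

Kulesza, A. and B. Taskar (2012). Determinantal point processes for machine learning. \emph{Foundations and Trends in Machine Learning} 5, 123--286.

Lov\'asz, L. and S. Vempala (2007). The geometry of logconcave functions and sampling algorithms. \emph{Random Structures \& Algorithms} 30, 307--358.

Megiddo, N. (1985). A note on the generality of the self-dual algorithm with various starting points. \emph{Methods of Operations Research} 49, 271--275.

Schuchman, L. (1964). Dither signals and their effect on quantization noise. \emph{IEEE Transactions on Communication Technology} 12, 162--165.

Smale, S. (1983). On the average number of steps of the simplex method of linear programming. \emph{Mathematical Programming} 27, 241--262.

Spielman, D. A. and S.-H. Teng (2004). Smoothed analysis of algorithms: Why the simplex algorithm usually takes polynomial time. \emph{Journal of the ACM} 51, 385--463.

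Todd, M. J. (1986). Polynomial expected behavior of a pivoting algorithm for linear complementarity and linear programming problems. \emph{Mathematical Programming} 35, 173--192.

Wendel, J. G. (1962). A problem in geometric probability. \emph{Mathematica Scandinavica} 11, 109--111.

\endgroup
\end{document}
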